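\documentclass[12pt]{article}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}[theorem]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vZ}{\mathbf{Z}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\tr}{\tau^{\mathrm r}}
\newcommand{\te}{\tau^{\mathrm e}}
\newcommand{\Rr}{R^{\mathrm r}}
\newcommand{\Ree}{R^{\mathrm e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\begin{document}

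\title{Minimax estimation of treatment and interference effects\\ in observational studies on networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Forastiere, Airoldi and Mealli identified treatment and spillover effects on a network and found the bias of a naive estimator that ignores interference. We determine how accurately these effects can be estimated from a single network. For every network, exposure mapping, assignment mechanism and linear estimand, a convex program gives the minimax mean squared error within a factor $\pi/2$, and linear estimators attain this accuracy. This closes the gap between the known upper and lower bounds, and it proves a conjecture of Chen, Valiant and Valiant. We then evaluate the rate for the main effect under arbitrary neighborhood interference. If treatments are independent given covariates and satisfy overlap, the naive estimator is minimax up to a constant on every network, although it does not use the network. Its error is governed by cliques: the main effect at the realized neighborhood treatments can be estimated consistently if and only if the largest clique has size $o(n)$. For the expected main effect, the maximum degree takes the place of the clique number. The clique rate persists under Markov dependence of bounded degree among treatments, and under any dependence with conditional overlap when the network is a perfect graph. It does not persist in general: we construct networks on which such dependence turns a polynomial rate into a logarithmic one.
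\end{abstract}

\section{Introduction}

\subsection{Motivation}

A vaccine given to one student may protect her friends, and a coupon given to one customer may change what his relatives buy. Studies of such treatments are often analyzed as though the units were isolated, sometimes because the ties between them were never recorded. \citet{FAM}, henceforth FAM, proved two basic results about this situation. Their Theorem~1 identifies the average dose-response function of the individual and neighborhood treatments. Their Theorem~2.A and its corollaries give the bias of a naive estimator that ignores interference, and show that the bias vanishes when a unit's treatment is conditionally independent of its neighborhood treatment.

Both results concern expectations. A network is usually observed once, and an unbiased estimate may then be far from its target. Suppose that all $n$ units are linked, that treatments are assigned by fair coins, and that a unit's outcome is $1$ or $-1$ according to the parity of the number of other units treated. No unit's own treatment has any effect. The naive inverse probability weighted estimator is unbiased, yet it equals $\pm2$ for every $n$.

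We therefore ask three questions. When can an identified effect be estimated, and at what rate? How large is the error of the naive estimator on a given network, and can an estimator that knows the network do better? Which of the answers survive when the treatments of different units are dependent?

\subsection{Related work}

The closest work on the naive estimator is \citet{SAH}. Under Bernoulli assignment they bound its mean squared error for the expected main effect by a multiple of $d_{\rm avg}/n$. Here $d_{\rm avg}$ is the average number of units that share an influencing treatment with a given unit. The same measure appears in the recent analysis of \citet{KAR}. It can be as large as the square of the degree, and the bound says nothing about dense networks. \citet{LiWager} and \citet{ParkWager} obtain root-$n$ rates on dense networks, assuming that outcomes are smooth functions of the fraction of treated neighbors and that the network has a graphon structure or limit. \citet{Owusu} study the role of independence between treatments in identification.

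A minimax theory for interference has appeared only recently. \citet{KHS} optimize over designs and estimators and bound the risk through a conflict graph. \citet{KA} treat fixed, restricted and unrestricted designs with general exposure mappings \citep{AronowSamii} and linear estimands. In both papers the upper and lower bounds match in particular settings but not in general.

Outside causal inference, \citet{CVV} study the estimation of a mean of bounded values under an arbitrary known sampling law. They show that a semidefinite program finds a linear estimator within a factor $\pi/2$ of the best \emph{linear} estimator. They conjecture that nonlinear estimators can gain at most a constant factor.

\subsection{Contributions}

Our first result, Theorem~\ref{thm:general}, determines the minimax risk of any linear estimand within a factor $\pi/2$, for every network, exposure mapping and assignment mechanism. It turns identification into a necessary and sufficient condition for consistent estimation. It gives matching bounds, up to this factor, for the all-estimator problems of \citet{KHS} and \citet{KA}, and it proves the conjecture of \citet{CVV}. The program and the upper bound are essentially those of \citet{CVV}. What is new is the lower bound against all estimators.

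Our second result, Theorem~\ref{thm:naive}, strengthens the conclusion of FAM from unbiasedness to optimality when treatments are independent given covariates. On every network we find the minimax rate of the main effect as an explicit function of the graph, and the naive estimator attains it. For the effect at the realized neighborhood treatments the rate depends only on the cliques. It is $1/n$ on every triangle-free network, however dense, with no smoothness assumption on the outcomes. For the expected effect, the theorem replaces the bound of \citet{SAH} by the exact rate.

It is natural to hope that the clique rate needs only overlap, and not independence. Theorem~\ref{thm:dependent} proves this for two broad classes of problems. Theorem~\ref{thm:counter} disproves it in general.

Section~\ref{sec:setting} sets up the problem and gives the general minimax theorem. Section~\ref{sec:naive} treats the naive estimator, and Section~\ref{sec:dependent} treats propensity score-based estimators for dependent treatments. Section~\ref{sec:concl} discusses what remains open. The proofs are in Appendix~\ref{app:proofs}.

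\section{Estimation under neighborhood interference}
\label{sec:setting}

\subsection{Notation}

The units are $\N=\{1,\dots,n\}$. The network $G$ gives each unit $i$ a set $\N_i\subseteq\N\setminus\{i\}$ of neighbors, whose treatments may affect it. Write $\N_i^+=\N_i\cup\{i\}$. The network may be directed, except in Section~\ref{sec:dependent}. A \emph{clique} is a set of units, each of which is a neighbor of all the others. The size of the largest clique is $\omega(G)$. The set of units that $j$ may affect is $C_j=\{i:j\in\N_i^+\}$, and $\Delta(G)=\max_j|C_j|-1$. In an undirected network $C_j=\N_j^+$ and $\Delta(G)$ is the maximum degree.

Unit $i$ has treatment $Z_i\in\{0,1\}$ and observed outcome $Y_i$. Its neighborhood treatment is $G_i=g_i(\vZ_{\N_i})$, where $g_i:\{0,1\}^{\N_i}\to\mathcal G_i$ is the exposure mapping.

\subsection{Potential outcomes and the assignment mechanism}

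\begin{assumption}[Neighborhood Interference]\label{ass:ni}
There are potential outcomes $Y_i(z,g)$, for $z\in\{0,1\}$ and $g\in\mathcal G_i$, such that $Y_i=Y_i(Z_i,G_i)$.
\end{assumption}

\begin{assumption}[Unconfounded Assignment]\label{ass:unconf}
Given the network, the covariates and all potential outcomes, the law $P$ of $\vZ$ does not depend on the potential outcomes.
\end{assumption}

Both assumptions are in force throughout. Assumption~\ref{ass:unconf} is the joint version of the unit-by-unit assumption of FAM, and is stronger than theirs. Their version leaves the dependence between units free, and so cannot control a variance. We condition on the network, the covariates and the potential outcomes, so that $\vZ$ is the only source of randomness. In particular, $p_i=P(Z_i=1)$ is the propensity score of unit $i$.

Collect the potential outcomes in a table $y\in\R^K$, where $K$ is the set of cells $(i,z,g)$. An assignment $\vz$ reveals the cells
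\[
O(\vz)=\{(i,z_i,g_i(\vz_{\N_i})):i\in\N\}.
\]
We assume that $y$ belongs to a class
\begin{equation}\label{eq:class}
\mathcal Y=\{y:(y_k^2)_{k\in K}\in\mathcal Q\},\qquad \mathcal Q\subset[0,\infty)^K\text{ nonempty, compact and convex}.
\end{equation}
This is the quadratic convexity of \citet{DLM}. It covers bounded outcomes, $\mathcal Q=[0,1]^K$, and bounds on moments of any order $q\ge2$. From Section~\ref{sec:naive} on, we take $|y_k|\le1$.

\subsection{Causal estimands}

A \emph{linear estimand} has the form $\theta=\ip{a(\vZ)}{y}$, where the known vector $a(\vZ)\in\R^K$ may depend on the assignment. The dose-response function of FAM and all their main and spillover effects are linear estimands. We pay special attention to the \emph{realized} and \emph{expected main effects},
\begin{equation}\label{eq:effects}
\tr=\frac1n\sum_{i=1}^n\{Y_i(1,G_i)-Y_i(0,G_i)\},\qquad \te=\E[\tr].
\end{equation}
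The first is the average effect of changing a unit's own treatment while its neighbors keep the treatments they received. \citet{SAH} call the two quantities the assignment-conditional and the expected average treatment effect. They are the finite-population versions of the overall main effect that appears in the bias calculations of FAM.\footnote{FAM define this effect as $\sum_g\tau(g)P(G_i=g)$, where $\tau(g)$ is the main effect at level $g$. Their proof of unbiasedness uses $\sum_{x,g}\tau(g,x)P(G_i=g\mid x)P(x)$, which corresponds to \eqref{eq:effects}. The two can differ. If $X$ is a fair binary covariate, $\tau(g,x)=gx$ with $g$ binary, and $P(G_i=1\mid x)=1/4+x/2$, they equal $1/4$ and $3/8$. Theorem~\ref{thm:general} covers both.}

\subsection{From identification to minimax risk}

An estimator $\widehat\theta$ is any function of $\vZ$ and $y_{O(\vZ)}$. It may use $G$, the exposure mappings and $P$. The minimax risk is
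\[
R(P)=\inf_{\widehat\theta}\ \sup_{y\in\mathcal Y}\ \E(\widehat\theta-\theta)^2 .
\]
Let $R_{\rm lin}(P)$ be the same infimum over the linear estimators $\ip{w(\vZ)}{y}$, where $w(\vz)$ is supported on $O(\vz)$.

Let $\mathcal S$ be the set of positive semidefinite $K\times K$ matrices with diagonal in $\mathcal Q$. For $\Sigma\in\mathcal S$ and $W\sim N(0,\Sigma)$, put
\begin{equation}\label{eq:vz}
v_{\vz}(\Sigma)=\min_{w:\ \mathrm{supp}\,w\subseteq O(\vz)}(a(\vz)-w)^\top\Sigma\,(a(\vz)-w)
=\Var\big(\ip{a(\vz)}{W}\mid W_{O(\vz)}\big).
\end{equation}
As a minimum of linear functions, $v_\vz$ is concave and upper semicontinuous. Thus
\[
V(P)=\max_{\Sigma\in\mathcal S}\ \sum_{\vz}P(\vz)\,v_\vz(\Sigma)
\]
is the value of a convex program. It is the largest average posterior variance that a Gaussian table can leave.

\begin{theorem}[Minimax Risk of Linear Estimands]\label{thm:general}
For every network, exposure mapping, assignment mechanism, linear estimand and class \eqref{eq:class},
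\[
\frac2\pi\,V(P)\ \le\ R(P)\ \le\ R_{\rm lin}(P)\ \le\ V(P).
\]
The constant $2/\pi$ cannot be increased.
\end{theorem}
\noindent\textit{Proof}. See Appendix~\ref{app:general}.

\begin{cor}\label{cor:design}
Along any sequence of problems, the worst-case mean squared error of some estimator tends to zero if and only if $V(P)\to0$. For any class $\mathcal P$ of designs,
\[
\frac2\pi\inf_{P\in\mathcal P}V(P)\le\inf_{P\in\mathcal P}R(P)\le\inf_{P\in\mathcal P}V(P).
\]
If $\mathcal P$ consists of all laws on a set $\mathcal Z$ of feasible assignments, and $a(\cdot)$ does not depend on $P$, then
\[
\inf_{P\in\mathcal P}V(P)=\max_{\Sigma\in\mathcal S}\ \min_{\vz\in\mathcal Z}v_\vz(\Sigma).
\]
\end{cor}
\noindent\textit{Proof}. See Appendix~\ref{app:general}.

\medskip
A Gaussian table is unbounded, so it is not a legitimate prior. The proof replaces each entry by its sign, which is the rounding of \citet{Rietz} and \citet{Nesterov}. The key point is that the Gaussian prediction residual is independent of everything observed, and remains correlated with the rounded estimand.

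The inequalities use only that $K$ is finite and that $\vZ$ takes finitely many values. Letting $\vZ$ index the pair of sample and target sets gives the conjecture of \citet{CVV}, with constant $\pi/2$. Cells that are unrestricted and do not enter the estimand may be deleted from $K$, since the lower bound can set them to zero and the upper bound can ignore them.

The program may have exponential size. We make no claim that it can be solved efficiently, and \citet{KHS} conjecture that sharp analyses of this kind are computationally hard. For main effects, however, we can evaluate it up to a constant.

\section{Error of the Naive Estimator}
\label{sec:naive}

\subsection{Naive Estimator}

For $e\in(0,1)$ let
\[
\xi_i(e)=\frac{Z_i}{e}-\frac{1-Z_i}{1-e}=\frac{Z_i-e}{e(1-e)} .
\]
An analyst who assumes no interference may use
\[
\widehat\tau=\frac1n\sum_{i=1}^n\xi_i(p_i)\,Y_i .
\]
This estimator involves neither the network nor the exposure mappings.

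We compare it with estimators that know the network but place no restriction on how a unit responds to its neighbors. Accordingly, $\Rr(G,P)$ and $\Ree(G,P)$ denote the minimax risks of $\tr$ and $\te$ when every $g_i$ is the identity and $|y_k|\le1$. This model contains the model of every other exposure mapping, so all upper bounds below hold for arbitrary $g_i$.

\subsection{Outline of Results}

For a finite list $\F$ of subsets that cover $\N$, define
\begin{equation}\label{eq:kappa}
\kappa(\F)=\min\Big\{\sum_{i=1}^n\frac1{x_i}\ :\ x_i>0,\quad \sum_{i\in C}x_i\le1\ \text{ for all }C\in\F\Big\}.
\end{equation}
Let $\kappa(G)$ be this number for the list of cliques, and $\nu(G)$ this number for the list $C_1,\dots,C_n$. Lemma~\ref{lem:kappa} gives
\begin{equation}\label{eq:sandwich}
\begin{gathered}
\max\{n,\omega^2\}\le\kappa(G)\le n\omega,\\
\max\{n,(\Delta+1)^2\}\le\nu(G)\le n\min\{\Delta+1,\,d_{\rm avg}\},
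\end{gathered}
\end{equation}
where $d_{\rm avg}=n^{-1}\#\{(i,l):\N_i^+\cap\N_l^+\ne\emptyset\}$. The results of this section are as follows.
\begin{itemize}
\item Theorem~\ref{thm:naive} shows that, under independent treatments, the minimax rates are $\kappa(G)/n^2$ and $\nu(G)/n^2$, and that $\widehat\tau$ attains both.
\item Corollary~\ref{cor:consistent} characterizes the networks on which consistent estimation is possible.
\item Corollary~\ref{cor:estimated} allows the propensity score to be estimated.
\item Proposition~\ref{prop:bias} gives the exact worst-case bias under dependent treatments.
\end{itemize}

\subsection{Error of the Naive Estimator When Treatments Are Independent}

\begin{theorem}[Optimality of the Naive Estimator]\label{thm:naive}
Let $Z_1,\dots,Z_n$ be independent, with $\eta\le p_i\le1-\eta$ for some $\eta\in(0,1/2]$. On every network $G$,
\begin{align}
\frac{2}{\pi}\,\frac{\kappa(G)}{n^2}&\ \le\ \Rr(G,P)\ \le\ \sup_y\E(\widehat\tau-\tr)^2\ \le\ \frac{1}{\eta(1-\eta)}\,\frac{\kappa(G)}{n^2},\label{eq:realized}\\
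\frac{8\eta^2}{\pi}\,\frac{\nu(G)}{n^2}&\ \le\ \Ree(G,P)\ \le\ \sup_y\E(\widehat\tau-\te)^2\ \le\ \frac{1}{\eta(1-\eta)}\,\frac{\nu(G)}{n^2}.\label{eq:expected}
\end{align}
The first inequality in \eqref{eq:realized} holds for every assignment mechanism $P$.
\end{theorem}
\noindent\textit{Proof}. See Appendix~\ref{app:naive}.

\medskip
With fair coins, the two ends of each chain differ by the factor $2\pi$. For the realized effect, knowing the network and choosing both the design and the estimator can therefore improve on coin tossing and the naive estimator by at most this factor.

\begin{cor}\label{cor:consistent}
Consider a sequence of networks satisfying the conditions of Theorem~\ref{thm:naive}, with $\eta$ fixed. Then $\Rr(G,P)\to0$ if and only if $\omega(G)=o(n)$, and $\Ree(G,P)\to0$ if and only if $\Delta(G)=o(n)$. Whenever either risk tends to zero, so does the corresponding risk of $\widehat\tau$.
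\end{cor}
\noindent\textit{Proof}. Combine Theorem~\ref{thm:naive} with \eqref{eq:sandwich}.

\medskip
Cliques arise for the following reason. Expand the error of unit $i$ in products of centered treatments. Every product that occurs contains $Z_i$ and involves only units of $\N_i^+$. Two units can share a product only if each is a neighbor of the other, so errors accumulate only within cliques.

Polynomial expansions of this kind have been used under smoothness or low-degree assumptions by \citet{LiWager} and \citet{CEY}. The upper bound in \eqref{eq:expected} is a weighted variance inequality for functions that read each variable a limited number of times, in the spirit of \citet{Finner}. To our knowledge, the clique bound and both lower bounds are new. Table~\ref{tab:rates} gives examples.

\begin{table}[t]
\centering
\caption{Order of the minimax mean squared error under independent treatments, and the earlier upper bound $d_{\rm avg}/n$ for $\te$. The last row holds with high probability. The entries are derived in Appendix~\ref{app:kappa}.}
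\label{tab:rates}
\begin{tabular}{lccc}
\toprule
Network & $\tr$ & $\te$ & $d_{\rm avg}/n$\\
\midrule
Disjoint cliques of size $m$ & $m/n$ & $m/n$ & $m/n$\\
$d$-regular, girth at least $5$ & $1/n$ & $d/n$ & $d^2/n$\\
Complete bipartite & $1/n$ & $1$ & $1$\\
Erd\H{o}s--R\'enyi, edge probability $1/2$ & $(\log n)/n$ & $1$ & $1$\\
\bottomrule
\end{tabular}
\end{table}

In an observational study the $p_i$ are unknown. This does not affect the rate under the usual models for the propensity score.

\begin{cor}\label{cor:estimated}
Assume the conditions of Theorem~\ref{thm:naive}.
\begin{enumerate}
\item Suppose that $p_i$ is constant on each of $J$ known subclasses, of sizes $n_1,\dots,n_J$. Let $\widehat\tau_{\rm sub}=\sum_s(n_s/n)(\overline Y_{s1}-\overline Y_{s0})$, where $\overline Y_{sz}$ is the mean outcome in arm $z$ of subclass $s$, and an empty mean is zero. Then
\[
\E(\widehat\tau_{\rm sub}-\tr)^2\le\frac{\big(\sqrt{\kappa(G)}+\sqrt{nJ}\big)^2}{\eta(1-\eta)\,n^2},
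\]
and the same holds with $\te$ and $\nu(G)$.
\item Replacing each $p_i$ by any estimate $\widehat p_i\in[\eta/2,1-\eta/2]$ changes $\widehat\tau$ by at most $2\eta^{-2}n^{-1}\sum_i|\widehat p_i-p_i|$.
\end{enumerate}
\end{cor}
\noindent\textit{Proof}. See Appendix~\ref{app:estimated}.

\medskip
Since $\kappa(G)\ge n$ and $\nu(G)\ge n$, the minimax rates are retained when $J$ is bounded, or when $n^{-1}\sum_i\E(\widehat p_i-p_i)^2=O(1/n)$. No sample splitting is needed.

\subsection{Bias of the Naive Estimator When Treatments Are Dependent}

The next statement is a sharp form of the bias formula of FAM. Write $d_{\rm TV}$ for total variation distance and $\mathcal L$ for the law of a random variable.

\begin{prop}\label{prop:bias}
For any exposure mappings and any $P$ with $0<p_i<1$ for all $i$,
\[
\sup_y\big|\E\widehat\tau-\te\big|=\frac2n\sum_{i=1}^n d_{\rm TV}\big(\mathcal L(G_i\mid Z_i=1),\,\mathcal L(G_i\mid Z_i=0)\big).
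\]
\end{prop}
\noindent\textit{Proof}. See Appendix~\ref{app:estimated}.

\medskip
Thus independence of $Z_i$ and $G_i$ for each $i$ is necessary, as well as sufficient, for $\widehat\tau$ to be unbiased for all tables. It is not sufficient for consistency. If the network has no edges and a single coin decides all treatments, the condition holds, but one arm is never observed. Some restriction on the joint law of the treatments is unavoidable.

\section{Propensity Score-Based Estimators for Dependent Treatments}
\label{sec:dependent}

In this section the network is undirected, $P$ is known, and the estimand is $\tr$.

\begin{assumption}[Conditional Overlap]\label{ass:overlap}
Every assignment has positive probability, and $\eta\le P(Z_i=1\mid\vZ_{-i})\le1-\eta$ for all $i$.
\end{assumption}

By averaging, the same bounds hold given any subset of the other treatments.

\subsection{Conditional Propensity Score Estimators}

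The first estimator conditions on all other treatments:
\[
\widehat\tau_{\rm c}=\frac1n\sum_{i=1}^n\xi_i(e_i)\,Y_i,\qquad e_i=P(Z_i=1\mid\vZ_{-i}).
\]
The second averages over independent sets of $G$, that is, sets containing no edge. For such a set $I$ and $i\in I$, let
\[
e_i^I=P\big(Z_i=1\mid \vZ_{\N\setminus I},\ (Z_j)_{j\in I,\,j<i}\big).
\]
Let $\rho$ be a law on independent sets with $r_i=\rho\{I:i\in I\}>0$ for all $i$, and put
\[
\widehat\tau_\rho=\frac1n\sum_I\rho(I)\sum_{i\in I}\frac{\xi_i(e_i^I)\,Y_i}{r_i},\qquad
\kappa^*(G)=\min_\rho\sum_{i=1}^n\frac1{r_i}.
\]
Conditioning on the complement of an independent set goes back to the coding method of \citet{Besag}. Independent sets were used to design network experiments by \citet{KA18}. Here they enter only through the weights.

\begin{theorem}[Dependent Treatments]\label{thm:dependent}
Let Assumption~\ref{ass:overlap} hold.
\begin{enumerate}
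\item Suppose that $\N$ can be split into $q$ blocks such that the treatments in each block are independent given those outside it. Then
\[
\sup_y\E(\widehat\tau_{\rm c}-\tr)^2\le\frac{q\,\kappa(G)}{\eta(1-\eta)\,n^2}.
\]
\item With no further condition on $P$, an optimal $\rho$ gives
\[
\sup_y\E(\widehat\tau_\rho-\tr)^2\le\frac{\kappa^*(G)}{\eta(1-\eta)\,n^2}.
\]
Moreover $\kappa(G)\le\kappa^*(G)\le\min\{n\chi(G),\sum_i|\N_i^+|\}$, where $\chi(G)$ is the chromatic number. If $G$ is perfect, then $\kappa^*(G)=\kappa(G)$.
\end{enumerate}
\end{theorem}
\noindent\textit{Proof}. See Appendix~\ref{app:dependent}.

\medskip
Recall that the lower bound $2\kappa(G)/(\pi n^2)$ holds for every $P$. The minimax rate is therefore $\kappa(G)/n^2$ in two further cases.

The first is that of a Markov random field of treatments whose dependence graph has bounded degree $D$. Part 1 applies with $q=D+1$, and the dependence graph need not be related to $G$. The second is that of a perfect network, such as a bipartite graph, a chordal graph or a union of disjoint cliques. There the treatments may depend on one another in any way that respects conditional overlap.

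\subsection{The Clique Rate Can Fail Under Conditional Overlap}

\begin{theorem}\label{thm:counter}
There is a constant $c>0$ such that, for infinitely many $n$, there are a network $G$ on $n$ units and a mechanism $P$ with the following properties.
\begin{enumerate}
\item Under independent fair coins, $\sup_y\E(\widehat\tau-\tr)^2\le16\,n^{-0.18}$.
\item The mechanism $P$ has $p_i=1/2$ for all $i$, and satisfies Assumption~\ref{ass:overlap} with $\eta=1/4$.
\item $\Rr(G,P)\ge c\,(\log n\,\log\log n)^{-2}$.
\end{enumerate}
\end{theorem}
\noindent\textit{Proof}. See Appendix~\ref{app:counter}.

\medskip
The mechanism does no more than balance about $\log_2 n$ binary covariates between the arms. It has the form of the norm-based mechanisms of \citet{HardtTalwar}. The network is the non-orthogonality graph of these covariates, whose cliques are small by the method of \citet{FW}, in the form given by \citet{Nilli}. Balance makes each unit's treatment weakly predictable from those of its neighbors, and this lets interference imitate a main effect.

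\section{Concluding Remarks}
\label{sec:concl}

For a known unconfounded mechanism, one convex program determines within a factor $\pi/2$ how well any linear effect can be estimated on a network. For main effects under independent treatments the answer is explicit, and ignoring interference costs only a constant factor in the worst case. The choice of estimand matters a great deal. On a dense network the realized effect may be estimable at the parametric rate while its expectation cannot be estimated at all.

The results have three limitations. First, the lower bounds of Theorem~\ref{thm:naive} concern unrestricted exposure mappings. If a coarser mapping is known to be correct, the upper bounds remain valid but may not be optimal, and we have only the variational answer of Theorem~\ref{thm:general}. Second, we have treated unknown propensity scores only for independent treatments.

Third, Theorem~\ref{thm:counter} shows that the clique \emph{rate} fails under conditional overlap alone, but its lower bound still tends to zero. We do not know whether $\omega(G)=o(n)$ suffices for \emph{consistency} under every mechanism with conditional overlap. The condition is necessary by Theorem~\ref{thm:naive}, and $\chi(G)=o(n)$ is sufficient by Theorem~\ref{thm:dependent}.

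\appendix

\section{Proofs}
\label{app:proofs}

\subsection{Proof of Theorem \ref{thm:general} and Corollary \ref{cor:design}}
\label{app:general}

We use the minimax theorem of \citet{Sion} in the following form. Let $F(w,\Sigma)$ be convex and continuous in $w$ on a convex set, and concave and upper semicontinuous in $\Sigma$ on a compact convex set. Then $\inf_w\max_\Sigma F=\max_\Sigma\inf_wF$. The set $\mathcal S$ is compact and convex, since the entries of a positive semidefinite matrix are bounded by its largest diagonal entry.

\paragraph{Upper bound.} For weights $w=(w(\vz))_\vz$ supported on the observed cells, let
\[
F(w,\Sigma)=\sum_\vz P(\vz)\,(a(\vz)-w(\vz))^\top\Sigma\,(a(\vz)-w(\vz)).
\]
The risk of the linear estimator at $y\in\mathcal Y$ is $F(w,yy^\top)$, and $yy^\top\in\mathcal S$. Hence
\[
R(P)\le R_{\rm lin}(P)\le\inf_w\max_\Sigma F(w,\Sigma)=\max_\Sigma\inf_wF(w,\Sigma)=V(P).
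\]
The last step minimizes over each $w(\vz)$ separately.

\paragraph{Lower bound.} Fix $\Sigma\in\mathcal S$ and an estimator $\widehat\theta$. Draw $W\sim N(0,\Sigma)$ independently of $\vZ$, and set
\[
y_k=\sigma_k\sgn(W_k),\qquad\sigma_k=\Sigma_{kk}^{1/2},\qquad \sgn(0)=1.
\]
Then $(y_k^2)_k$ is the diagonal of $\Sigma$, so $y\in\mathcal Y$ always.

Fix $\vz$ and write $a=a(\vz)$ and $O=O(\vz)$. Let $w$ attain the minimum in \eqref{eq:vz}, and let $U=\ip{a-w}{W}$. By the normal equations, $U$ is uncorrelated with $W_O$, and hence independent of it. It follows that
\[
\Cov(U,\ip aW)=\E U^2=v_\vz(\Sigma).
\]
The estimate $\widehat\theta(\vz,y_O)$ is a function of $W_O$ with finitely many values, so $\E[U\widehat\theta]=0$.

If $\sigma_k>0$, then $\E[U\mid W_k]=\Cov(U,W_k)W_k/\sigma_k^2$ and $\E|W_k|=\sigma_k\sqrt{2/\pi}$. Therefore
\[
\E[Uy_k]=\sqrt{2/\pi}\,\Cov(U,W_k).
\]
If $\sigma_k=0$, both sides vanish. Summing with coefficients $a_k$,
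\[
\E\big[U(\ip ay-\widehat\theta)\big]=\sqrt{2/\pi}\;v_\vz(\Sigma).
\]
The Cauchy--Schwarz inequality now gives $\E(\ip ay-\widehat\theta)^2\ge(2/\pi)v_\vz(\Sigma)$, which is trivial if $v_\vz(\Sigma)=0$. Average over $\vz\sim P$. The worst-case risk of $\widehat\theta$ is at least its average risk over $y$, and maximizing over $\Sigma$ gives $R(P)\ge(2/\pi)V(P)$.

\paragraph{Sharpness.} By an example of Grothendieck \citep[see][]{AlonNaor}, the ratio
\[
\max_{\Sigma\succeq0,\ \Sigma_{kk}\le1}\mathrm{trace}(M\Sigma)\ \Big/\ \max_{|y_k|\le1}y^\top My
\]
can be arbitrarily close to $\pi/2$ for positive semidefinite $M$. Take bounded outcomes, an empty network, and a group of units that are never treated. Let $a(\vZ)$ be supported on their treated cells, and let it depend on the treatments of the other units so that $\E[aa^\top]=M$. A spectral decomposition of $M$ provides such an $a$.

The estimator $0$ shows that $R(P)$ is at most the denominator. Taking $\Sigma$ to vanish outside those cells shows that $V(P)$ is at least the numerator.

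\paragraph{The corollary.} The first two claims are immediate. For the last, apply the minimax theorem to $\sum_\vz P(\vz)v_\vz(\Sigma)$, which is linear in $P$ and concave in $\Sigma$. For fixed $\Sigma$, its minimum over $P$ is attained at a point mass.\qed

\subsection{Two lemmas on the program \eqref{eq:kappa}}
\label{app:kappa}

The minimum in \eqref{eq:kappa} is attained, since $x_i\le1$ and the objective diverges as any $x_i\to0$.

\begin{lemma}\label{lem:kappa}
Let $s_i$ be the size of the largest member of $\F$ that contains $i$.
\begin{enumerate}
\item We have $n\le\kappa(\F)\le\sum_is_i$. Also $\kappa(\F)\ge\sum_l|D_l|^2$ for any disjoint members $D_l$ of $\F$.
\item There are numbers $b_{iC}\ge0$, equal to zero unless $i\in C$, such that
\[
\sum_{C\in\F}b_{iC}^2=1\quad\text{for all }i,\qquad\sum_{C\in\F}\Big(\sum_ib_{iC}\Big)^2=\kappa(\F).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
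Every feasible $x$ has $x_i\le1$. By Cauchy--Schwarz it also has $\sum_{i\in C}1/x_i\ge|C|^2$ for $C\in\F$. The choice $x_i=1/s_i$ is feasible. This proves part 1.

For part 2, let $x$ be optimal. The constraints are linear, so there are Karush--Kuhn--Tucker multipliers $\lambda_C\ge0$ with
\[
x_i^{-2}=\sum_{C\ni i}\lambda_C,\qquad\sum_{i\in C}x_i=1\ \text{ whenever }\lambda_C>0.
\]
Hence $\sum_C\lambda_C=\sum_C\lambda_C\sum_{i\in C}x_i=\sum_i1/x_i=\kappa(\F)$. Take $b_{iC}=x_i\sqrt{\lambda_C}$ for $i\in C$. Then $\sum_Cb_{iC}^2=1$ and $(\sum_ib_{iC})^2=\lambda_C$.
\end{proof}

Part 1 gives \eqref{eq:sandwich}. For the bound involving $d_{\rm avg}$, note that if $i\in C_j$, then every $l\in C_j$ has $j\in\N_i^+\cap\N_l^+$.

It also gives Table~\ref{tab:rates}, with two more observations. In a $d$-regular network, summing the constraints gives $(d+1)\sum_ix_i\le n$, so $\nu(G)=n(d+1)$. In the Erd\H{o}s--R\'enyi graph, with high probability $\omega=O(\log n)$ and the units can be partitioned into $O(n/\log n)$ cliques \citep{AlonSpencer}, so $\kappa(G)$ has order $n\log n$.

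For independent treatments, the functions
\[
\phi_T=\prod_{j\in T}\frac{Z_j-p_j}{\sqrt{p_j(1-p_j)}},\qquad T\subseteq\N,
\]
form an orthonormal basis of the functions of $\vZ$. Write $\widehat f(T)=\E[f\phi_T]$. A function of $\vZ_A$ has $\widehat f(T)=0$ unless $T\subseteq A$.

\begin{lemma}\label{lem:fourier}
Let the treatments be independent. Suppose that, for each $T$, the set $A_T=\{i:\widehat f_i(T)\neq0\}$ is contained in a member of $\F$. Then every feasible $x$ in \eqref{eq:kappa} satisfies
\[
\E\Big(\sum_if_i\Big)^2\le\sum_i\frac{\E f_i^2}{x_i}.
\]
\end{lemma}

\begin{proof}
By Cauchy--Schwarz,
\[
\Big(\sum_i\widehat f_i(T)\Big)^2\le\Big(\sum_{i\in A_T}x_i\Big)\sum_i\frac{\widehat f_i(T)^2}{x_i}\le\sum_i\frac{\widehat f_i(T)^2}{x_i}.
\]
Sum over $T$ and apply Parseval's identity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:naive}}
\label{app:naive}

Let $\tau_i=Y_i(1,G_i)-Y_i(0,G_i)$ and $m_i(e)=(1-e)Y_i(1,G_i)+eY_i(0,G_i)$. Checking the cases $Z_i=0$ and $Z_i=1$ gives, for every $e\in(0,1)$,
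\begin{equation}\label{eq:identity}
\xi_i(e)Y_i-\tau_i=\xi_i(e)\,m_i(e),\qquad|m_i(e)|\le1.
\end{equation}
The middle inequalities in \eqref{eq:realized} and \eqref{eq:expected} hold by definition.

\paragraph{Upper bound for $\tr$.} By \eqref{eq:identity}, $n(\widehat\tau-\tr)=\sum_if_i$ with $f_i=\xi_i(p_i)m_i(p_i)$. We have $\E f_i^2\le1/\{p_i(1-p_i)\}\le1/\{\eta(1-\eta)\}$.

The function $f_i$ is $\phi_{\{i\}}$ times a function of $\vZ_{\N_i}$. So $\widehat f_i(T)\ne0$ implies $i\in T\subseteq\N_i^+$. If $i$ and $j$ are distinct members of $A_T$, then $j\in T\subseteq\N_i^+$ and $i\in T\subseteq\N_j^+$. Thus $A_T$ is a clique, and Lemma~\ref{lem:fourier} gives the bound.

\paragraph{Upper bound for $\te$.} The functions $f_i$ above have mean zero, so $\E\widehat\tau=\te$. Now take instead $f_i=\xi_i(p_i)Y_i-\E[\xi_i(p_i)Y_i]$. Again $\E f_i^2\le1/\{\eta(1-\eta)\}$. Here $\widehat f_i(T)\neq0$ implies $\emptyset\ne T\subseteq\N_i^+$. Hence $A_\emptyset$ is empty, and $A_T\subseteq C_j$ for any $j\in T$. Lemma~\ref{lem:fourier} applies with the list $C_1,\dots,C_n$.

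\medskip
For the lower bounds we use Theorem~\ref{thm:general}. With identity exposure mappings, a centered Gaussian table is a family $W_i(\vz)$ in which $W_i$ depends on $\vz$ only through $\vz_{\N_i^+}$. Its covariance belongs to $\mathcal S$ if all variances are at most one. Conditioning on more Gaussian variables can only decrease the variance in \eqref{eq:vz}. Write $S_j=2z_j-1$ and $S_T=\prod_{j\in T}S_j$.

\paragraph{Lower bound for $\tr$.} Take $b_{iC}$ from Lemma~\ref{lem:kappa} for the list of cliques, and put $b_C=\sum_ib_{iC}$. With independent standard normal variables $A_C$ and $B_C$, define
\[
W_i(\vz)=\frac1{\sqrt2}\sum_{C\ni i}b_{iC}\big(A_C\,S_{C\setminus\{i\}}+B_C\,S_i\big).
\]
A clique containing $i$ lies in $\N_i^+$, so this is a valid table. All its variances equal one. The terms in $A_C$ do not involve $z_i$, so at every $\vz$ the realized main effect of the table is
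\[
\frac{\sqrt2}{n}\sum_Cb_CB_C .
\]
On the other hand, $S_{C\setminus\{i\}}=S_iS_C$ for $i\in C$, so
\[
W_i(\vz)=\frac{S_i}{\sqrt2}\sum_{C\ni i}b_{iC}D_C,\qquad D_C=A_CS_C+B_C.
\]
For fixed $\vz$, the observed cells are thus functions of the $D_C$. Given all the $D_C$, the $B_C$ are independent with variance $1/2$. Therefore
\[
v_\vz(\Sigma)\ge\frac1{n^2}\sum_Cb_C^2=\frac{\kappa(G)}{n^2}\qquad\text{for every }\vz.
\]
Theorem~\ref{thm:general} gives the bound, whatever the mechanism $P$.

\paragraph{Lower bound for $\te$.} Take $b_{ij}=b_{iC_j}$ from Lemma~\ref{lem:kappa} for the list $C_1,\dots,C_n$, and put $b_j=\sum_ib_{ij}$. With independent standard normal variables $A_{j,0}$ and $A_{j,1}$, define
\[
W_i(\vz)=S_i\sum_{j\in\N_i^+}b_{ij}A_{j,z_j}.
\]
This is a valid table with unit variances. The main effect of unit $i$ at $\vz$ is
\[
b_{ii}(A_{i,0}+A_{i,1})+2\sum_{j\ne i}b_{ij}A_{j,z_j}.
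\]
Sum over $i$ and average over $\vZ\sim P$. In $n$ times the expected main effect, the coefficient of $A_{j,t}$ is
\[
b_{jj}+2P(Z_j=t)\sum_{i\neq j}b_{ij}\ \ge\ 2\eta\,b_j .
\]
At $\vz$, the observed cells are functions of the variables $A_{j,z_j}$, which are independent of the variables $A_{j,1-z_j}$. Hence
\[
v_\vz(\Sigma)\ge\frac{4\eta^2}{n^2}\sum_jb_j^2=\frac{4\eta^2\nu(G)}{n^2},
\]
and Theorem~\ref{thm:general} completes the proof.\qed

\subsection{Proof of Corollary \ref{cor:estimated} and Proposition \ref{prop:bias}}
\label{app:estimated}

Let $\pi_s$ be the propensity score in subclass $s$, and $n_{sz}$ the size of its arm $z$. Then
\[
n(\widehat\tau_{\rm sub}-\widehat\tau)=\sum_s\Big\{\overline Y_{s1}\Big(n_s-\frac{n_{s1}}{\pi_s}\Big)-\overline Y_{s0}\Big(n_s-\frac{n_{s0}}{1-\pi_s}\Big)\Big\}.
\]
This also holds when an arm is empty. Term $s$ is at most $|n_{s1}-n_s\pi_s|/\{\pi_s(1-\pi_s)\}$ in absolute value, so its $L^2$ norm is at most $\sqrt{n_s/\{\eta(1-\eta)\}}$. Since $\sum_s\sqrt{n_s}\le\sqrt{nJ}$, part 1 follows from Theorem~\ref{thm:naive} and the triangle inequality. Part 2 follows from $|\xi_i(\widehat p_i)-\xi_i(p_i)|\le2\eta^{-2}|\widehat p_i-p_i|$.

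For the proposition, \eqref{eq:identity} gives
\[
\E\widehat\tau-\te=\frac1n\sum_i\big\{\E[m_i(p_i)\mid Z_i=1]-\E[m_i(p_i)\mid Z_i=0]\big\}.
\]
Each $m_i(p_i)$ is a function of $G_i$ with values in $[-1,1]$. Every such function occurs, by taking $Y_i(0,g)=Y_i(1,g)$. The functions can be chosen separately for each $i$, and the supremum of term $i$ is twice the total variation distance.\qed

\subsection{Proof of Theorem \ref{thm:dependent}}
\label{app:dependent}

\paragraph{Part 1.} Let $x$ attain $\kappa(G)$. Fix a block $B$ and condition on $\vZ_{\N\setminus B}$. The treatments in $B$ are then independent, with probabilities $e_i\in[\eta,1-\eta]$. For $i\in B$, the function $f_i=\xi_i(e_i)m_i(e_i)$ is $Z_i-e_i$ times a function of $\vZ_{\N_i\cap B}$. The argument for the upper bound in \eqref{eq:realized}, applied to the network induced on $B$, gives
\[
\E\Big(\sum_{i\in B}f_i\Big)^2\le\frac1{\eta(1-\eta)}\sum_{i\in B}\frac1{x_i}.
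\]
By \eqref{eq:identity} and Cauchy--Schwarz, $n^2(\widehat\tau_{\rm c}-\tr)^2\le q\sum_B(\sum_{i\in B}f_i)^2$. Taking expectations proves part 1.

\paragraph{Part 2.} We have $\sum_I\rho(I)\sum_{i\in I}\tau_i/r_i=\sum_i\tau_i$. By \eqref{eq:identity},
\[
n(\widehat\tau_\rho-\tr)=\sum_I\rho(I)M_I,\qquad M_I=\sum_{i\in I}\frac{\xi_i(e_i^I)\,m_i(e_i^I)}{r_i}.
\]
Since $I$ is independent, $G_i$ is a function of $\vZ_{\N\setminus I}$ for each $i\in I$. Reveal $\vZ_{\N\setminus I}$ first, and then the treatments in $I$ in increasing order. Both $e_i^I$ and $m_i(e_i^I)$ are known before $Z_i$ is revealed, so the terms of $M_I$ are martingale differences. Term $i$ has second moment at most $r_i^{-2}/\{\eta(1-\eta)\}$. By Jensen's inequality,
\[
n^2\,\E(\widehat\tau_\rho-\tr)^2\le\sum_I\rho(I)\,\E M_I^2\le\frac1{\eta(1-\eta)}\sum_I\rho(I)\sum_{i\in I}\frac1{r_i^2}=\frac1{\eta(1-\eta)}\sum_i\frac1{r_i}.
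\]

An independent set meets a clique at most once. So $r$ is feasible in \eqref{eq:kappa}, and $\kappa(G)\le\kappa^*(G)$. A uniformly chosen class of an optimal coloring has $r_i=1/\chi(G)$. The set of units that precede all their neighbors in a uniformly random order is independent and has $r_i=1/|\N_i^+|$. This is the Caro--Wei argument \citep{AlonSpencer}.

Finally, in a perfect graph every nonnegative vector whose sum over each clique is at most one is a convex combination of indicator vectors of independent sets \citep{Chvatal}. The vector attaining $\kappa(G)$ is then of the form $r$, so $\kappa^*(G)=\kappa(G)$.\qed

\subsection{Proof of Theorem \ref{thm:counter}}
\label{app:counter}

\paragraph{The network.} Let $\ell$ be an odd prime and $d=4\ell$. The units are the vectors $u\in\{-1,1\}^d$ with an even number of negative entries, so $n=2^{d-1}$. This set is closed under negation. Two distinct units $u,u'$ are neighbors when $\ip u{u'}\ne0$. Any two units differ in an even number of coordinates, so all inner products are multiples of $4$.

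At least half the members of a clique share their first coordinate. Two distinct such members satisfy $0<|\ip u{u'}|<4\ell$, so $\ell$ does not divide $\ip u{u'}$. Over the field with $\ell$ elements, the function $h_u(t)=1-\ip ut^{\ell-1}$ therefore equals one at $u$ and zero at the other such members. These functions are linearly independent. On $\{-1,1\}^d$ each is a multilinear polynomial of degree less than $d/4$. The binary entropy of $1/4$ is less than $0.82$, so
\[
\omega(G)\le2\sum_{k<d/4}\binom dk\le2\cdot2^{0.82d}\le4n^{0.82}.
\]
Claim 1 follows from \eqref{eq:sandwich} and \eqref{eq:realized} with $\eta=1/2$.

\paragraph{The mechanism.} Put
\[
T(\vz)=\sum_uz_u\,u\in\mathbb Z^d,\qquad P(\vz)\propto\exp(-\|T(\vz)\|_\infty).
\]
Changing one treatment changes $\|T\|_\infty$ by at most one. All conditional treatment probabilities therefore lie between $1/(1+\exp(1))>1/4$ and its complement. Since $\sum_uu=0$, exchanging the two arms sends $T$ to $-T$ and preserves $P$. So $p_u=1/2$, and claim 2 holds.

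We next bound $T$. Let $L(s)$ be the number of subsets of $\{u:u_1=1\}$ with sum $s$. The remaining units are the negatives of these. The number of assignments with $T=t$ is therefore $\sum_sL(s)L(s-t)$, which by Cauchy--Schwarz is largest at $t=0$. It follows that $P(T=t)\le\exp(-\|t\|_\infty)$. Using $\|t\|_\infty\ge\|t\|_1/d$,
\[
\E\exp(\|T\|_\infty/2)\le\sum_{t\in\mathbb Z^d}\exp(-\|t\|_\infty/2)\le\Big(\sum_{k\in\mathbb Z}\exp\Big(-\frac{|k|}{2d}\Big)\Big)^d\le(1+4d)^d.
\]
Let $r=2d\log(1+4d)+2$ and $\mathcal E=\{\vz:\|T(\vz)\|_\infty\le r\}$. Markov's inequality gives $P(\mathcal E)\ge1/2$. Let $f(\vz)$ be the fraction of untreated units. By the symmetry between the arms,
\begin{equation}\label{eq:fraction}
\E[\mathbf 1_{\mathcal E}f]=P(\mathcal E)/2\ge1/4.
\end{equation}

\paragraph{The Gaussian table.} Define
\[
c_u(\vz)=d+\sum_{u'\in\N_u}z_{u'}\ip u{u'}=\ip u{T(\vz)}+d(1-z_u).
\]
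The first expression shows that $c_u$ depends only on $\vz_{\N_u}$. The second holds because every other unit outside $\N_u$ is orthogonal to $u$. It shows that $|c_u|\le2dr$ on $\mathcal E$.

Let $A_0\in\R$ and $A\in\R^d$ have independent standard normal entries. Set all untreated cells $W_u(0,\cdot)$ to zero, and set
\[
W_u(1,\vz_{\N_u})=\frac{c_uA_0-r\sqrt d\,\ip uA}{\sqrt5\,dr}\ \mathbf 1\{|c_u|\le2dr\}.
\]
Each variance is at most $(4d^2r^2+d^2r^2)/(5d^2r^2)=1$.

Fix $\vz\in\mathcal E$ and let $U=A_0+\ip{T(\vz)}A/(r\sqrt d)$. Then $\Var U\le2$, and
\[
\Cov\big(U,W_u(1,\vz_{\N_u})\big)=\frac{c_u-\ip u{T(\vz)}}{\sqrt5\,dr}=\frac{1-z_u}{\sqrt5\,r}.
\]
The observed cell of a treated unit is thus uncorrelated with $U$, and that of an untreated unit is zero. The realized main effect of the table is $n^{-1}\sum_uW_u(1,\vz_{\N_u})$, whose covariance with $U$ is $f(\vz)/(\sqrt5\,r)$. Subtracting a linear combination of observed cells does not change this covariance. By \eqref{eq:vz} and Cauchy--Schwarz,
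\[
v_\vz(\Sigma)\ge\frac{f(\vz)^2}{10r^2}\qquad\text{for }\vz\in\mathcal E.
\]
By \eqref{eq:fraction} and Jensen's inequality, $V(P)\ge1/(160r^2)$. Theorem~\ref{thm:general} gives $\Rr(G,P)\ge1/(80\pi r^2)$. Since $r=O(\log n\log\log n)$, claim 3 follows.\qed

\begin{thebibliography}{99}

\bibitem[Alon and Naor(2006)]{AlonNaor}
Alon, N. and Naor, A. (2006). Approximating the cut-norm via Grothendieck's inequality. \emph{SIAM Journal on Computing} 35, 787--803.

\bibitem[Alon and Spencer(2016)]{AlonSpencer}
Alon, N. and Spencer, J. H. (2016). \emph{The Probabilistic Method}, 4th ed. Wiley.

\bibitem[Aronow and Samii(2017)]{AronowSamii}
Aronow, P. M. and Samii, C. (2017). Estimating average causal effects under general interference, with application to a social network experiment. \emph{Annals of Applied Statistics} 11, 1912--1947.

\bibitem[Besag(1974)]{Besag}
Besag, J. (1974). Spatial interaction and the statistical analysis of lattice systems. \emph{Journal of the Royal Statistical Society, Series B} 36, 192--236.

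\bibitem[Chen et~al.(2020)]{CVV}
Chen, J. Y., Valiant, G. and Valiant, P. (2020). Worst-case analysis for randomly collected data. \emph{Advances in Neural Information Processing Systems} 33. arXiv:1911.03605.

\bibitem[Chv\'atal(1975)]{Chvatal}
Chv\'atal, V. (1975). On certain polytopes associated with graphs. \emph{Journal of Combinatorial Theory, Series B} 18, 138--154.

\bibitem[Cortez-Rodriguez et~al.(2023)]{CEY}
Cortez-Rodriguez, M., Eichhorn, M. and Yu, C. L. (2023). Exploiting neighborhood interference with low-order interactions under unit randomized design. \emph{Journal of Causal Inference} 11. arXiv:2208.05553.

\bibitem[Donoho et~al.(1990)]{DLM}
Donoho, D. L., Liu, R. C. and MacGibbon, B. (1990). Minimax risk over hyperrectangles, and implications. \emph{Annals of Statistics} 18, 1416--1437.

\bibitem[Finner(1992)]{Finner}
Finner, H. (1992). A generalization of H\"older's inequality and some probability inequalities. \emph{Annals of Probability} 20, 1893--1901.

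\bibitem[Forastiere et~al.(2021)]{FAM}
Forastiere, L., Airoldi, E. M. and Mealli, F. (2021). Identification and estimation of treatment and interference effects in observational studies on networks. \emph{Journal of the American Statistical Association} 116, 901--918. Theorem numbers refer to arXiv:1609.06245.

\bibitem[Frankl and Wilson(1981)]{FW}
Frankl, P. and Wilson, R. M. (1981). Intersection theorems with geometric consequences. \emph{Combinatorica} 1, 357--368.

\bibitem[Hardt and Talwar(2010)]{HardtTalwar}
Hardt, M. and Talwar, K. (2010). On the geometry of differential privacy. \emph{Proceedings of the 42nd ACM Symposium on Theory of Computing}, 705--714.

\bibitem[Kandiros et~al.(2026)]{KHS}
Kandiros, V., Harshaw, C. and S\"avje, F. (2026). A design-based minimax theory for network experiments. arXiv:2608.04909.

\bibitem[Karwa and Airoldi(2018)]{KA18}
Karwa, V. and Airoldi, E. M. (2018). A systematic investigation of classical causal inference strategies under mis-specification due to network interference. arXiv:1810.08259.

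\bibitem[Karwa and Airoldi(2026)]{KA}
Karwa, V. and Airoldi, E. M. (2026). Minimax designs and estimators for causal inference under network interference. arXiv:2611.08560.

\bibitem[Karwa et~al.(2026)]{KAR}
Karwa, V., Airoldi, E. M. and Rubin, D. B. (2026). Average versus expected causal effects under interference: Modeling assumptions and estimation bottlenecks. arXiv:2611.12690.

\bibitem[Li and Wager(2022)]{LiWager}
Li, S. and Wager, S. (2022). Random graph asymptotics for treatment effect estimation under network interference. \emph{Annals of Statistics} 50, 2334--2358.

\bibitem[Nesterov(1998)]{Nesterov}
Nesterov, Y. (1998). Semidefinite relaxation and nonconvex quadratic optimization. \emph{Optimization Methods and Software} 9, 141--160.

\bibitem[Nilli(1994)]{Nilli}
Nilli, A. (1994). On Borsuk's problem. \emph{Contemporary Mathematics} 178, 209--210.

\bibitem[Owusu and Avila M\'arquez(2026)]{Owusu}
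Owusu, J. and Avila M\'arquez, M. (2026). Causal identification under interference: The role of treatment assignment independence. arXiv:2604.22532.

\bibitem[Park and Wager(2026)]{ParkWager}
Park, B. and Wager, S. (2026). Treatment effect estimation under convergent network interference. arXiv:2603.25032.

\bibitem[Rietz(1974)]{Rietz}
Rietz, R. E. (1974). A proof of the Grothendieck inequality. \emph{Israel Journal of Mathematics} 19, 271--276.

\bibitem[S\"avje et~al.(2021)]{SAH}
S\"avje, F., Aronow, P. M. and Hudgens, M. G. (2021). Average treatment effects in the presence of unknown interference. \emph{Annals of Statistics} 49, 673--701.

\bibitem[Sion(1958)]{Sion}
Sion, M. (1958). On general minimax theorems. \emph{Pacific Journal of Mathematics} 8, 171--176.

\end{thebibliography}

\end{document}
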